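\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal{B}}

\title{On piecewise linear isometric hypersurfaces in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the embedding theorem of Burago and Zalgaller from polyhedral surfaces to polyhedral three-manifolds: every closed orientable three-manifold glued from Euclidean tetrahedra has a piecewise linear isometric immersion into $\R^4$, and such an embedding if it embeds smoothly. For flat manifolds we prove a piecewise linear Nash--Kuiper theorem in all dimensions. In particular, every flat $n$-torus is isometric to an embedded polyhedral hypersurface in $\R^{n+1}$.
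\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation: Folded hypersurfaces with a prescribed metric}

Olbermann \cite{Olb} studies surfaces that have to pay for the area on which they are curved. Their curvature is pushed into small sets, and in the limit it may be carried by folds. The metric is free to change in this process. Here we ask for a hypersurface that is flat away from finitely many folds, does not cross itself, and has exactly a given metric.

The metric must then be polyhedral. For surfaces there is no other metric obstruction: by a theorem of Burago and Zalgaller \cite{BZ}, every closed orientable polyhedral surface is isometric to an embedded polyhedron in $\R^3$. The corresponding problem in higher dimensions has remained open, see \cite{Sau}. To our knowledge this was so even for flat three-dimensional tori. We solve it in dimension three, and for flat manifolds in every dimension.

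\subsection{Statement of main results}

A \emph{polyhedral manifold} is a manifold glued from finitely many Euclidean simplices by isometries of their faces. A continuous map into $\R^N$ is a \emph{PL isometry} if it is affine and distance preserving on each simplex of some finite triangulation of its domain. We call it an immersion if it is locally injective, and an embedding if it is injective.

Let $g_0$ be the Euclidean metric. The \emph{defect} of a $C^1$ map $f:(M,g)\to\R^N$ is $g-f^*g_0$. The map is \emph{short} if its defect is nonnegative, and \emph{strictly short} if its defect is positive definite.

\begin{theorem}\label{thm:three}
Let $P$ be a closed, connected, orientable polyhedral three-manifold.
\begin{itemize}
\item[(i)] There is a PL isometric immersion $P\to\R^4$.
\item[(ii)] If the manifold underlying $P$ embeds smoothly into $\R^4$, then there is a PL isometric embedding $P\to\R^4$.
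\end{itemize}
\end{theorem}

\begin{theorem}\label{thm:flat}
Let $M$ be a closed flat $n$-manifold and $N>n$.
\begin{itemize}
\item[(i)] Every strictly short smooth immersion (embedding) $M\to\R^N$ is a uniform limit of PL isometric immersions (embeddings).
\item[(ii)] Every $C^1$ isometric immersion (embedding) $M\to\R^N$ is a limit of such maps in $W^{1,\infty}$.
\end{itemize}
\end{theorem}

Thus every polyhedral metric on $S^3$ is realized by an embedded polyhedron in $\R^4$. Since the $n$-torus embeds smoothly into $\R^{n+1}$, every flat $n$-torus is realized by one in $\R^{n+1}$.

\begin{remark}
\begin{itemize}
\item[(i)] We do not settle the problem for non-flat polyhedral manifolds of dimension $n\geq4$. Also, unlike Theorem \ref{thm:flat} and the result of \cite{BZ}, Theorem \ref{thm:three} does not assert that a given short map can be approximated.
\item[(ii)] The scheme of the proof resembles that of the upper bound in \cite{Olb}. There the tangent plane is frozen on small cubes, and a linear change of variables reduces the matter to a model problem over a horizontal plane, which is solved by rank-one constructions. We make a similar reduction under the isometry constraint. Our linear map is a Lorentz boost of the product of domain and target. It turns a folding of arbitrary complexity into an almost flat one, unless some face has an exceptional direction. A random choice of frames avoids these directions. No theorem of \cite{Olb} is used.
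\item[(iii)] Linear combinations of domain and target coordinates are a classical tool, used by Minty \cite{Mty} and Pogorelov \cite{Pog}. Filling a hole by the cone over the set where two distances agree is the device of Zalgaller \cite{Zal} and Brehm \cite{Bre}.
\end{itemize}
\end{remark}

\subsection{Scientific context}

Nash \cite{Nas} and Kuiper \cite{Kui} proved that short embeddings of positive codimension are approximable by $C^1$ isometric ones. If self-intersections are allowed, PL isometries of an $n$-dimensional polyhedron exist already into $\R^n$. This is due to Zalgaller \cite{Zal} for $n\leq4$, and to Krat \cite{Kra} and Akopyan \cite{Ako} in general. Minemyer \cite{Min} obtained PL isometric embeddings of $n$-dimensional polyhedra into $\R^{3n}$. For three-manifolds this gives $\R^9$, to be compared with $\R^4$ above. Polyhedral flat tori of dimension two are studied in \cite{LT}.

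\subsection{Comparison to the two-dimensional problem}

The proof in \cite{BZ} uses an acute triangulation and an explicit pleating of each triangle. Saucan \cite{Sau} has explained why it does not carry over to higher dimensions. We use no explicit pleats. A second difference is that the singular points of a polyhedral surface are isolated, whereas those of a three-manifold form a graph, which has to be folded as well. We let this graph run in a steep zigzag through the hypersurface.

\subsection{Some notation, plan of the paper}

On $V=\R^n\times\R^N$ we use the quadratic form
\[
Q(x,y)=|y|^2-|x|^2,
\]
and we split $y=(y',y'')\in\R^n\times\R^{N-n}$. The group of affine maps of $V$ whose linear part preserves $Q$ is denoted by $G$. A set $S\subset V$ is \emph{short} if $Q(p-q)\leq0$ for all $p,q\in S$, that is, if it is the graph of a $1$-Lipschitz map. A \emph{null simplex} is an $n$-simplex on whose direction space $Q$ vanishes. It is a piece of the graph of an affine isometry. The linear part $U=(U',U'')$ of that isometry is its \emph{slope}. Constants $C,c>0$ may change from line to line.

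Section \ref{sec:prelim} lists the results that we quote, and Section \ref{sec:aux} contains four lemmas. Theorem \ref{thm:flat} is proved in Section \ref{sec:flat}. The singular set of a three-manifold is treated in Section \ref{sec:three}.

\section{Preliminaries}\label{sec:prelim}

\begin{theorem}[\cite{Bre}, see also \cite{AT}]\label{thm:brehm}
Every $1$-Lipschitz map from a finite subset of a cube in $\R^N$ to $\R^N$ extends to a PL isometry of the cube.
\end{theorem}

By restriction to a subspace, the same holds for cubes in $\R^n$ with $n\leq N$.

\begin{theorem}[\cite{Nas,Kui}]\label{thm:NK}
Let $M$ be a closed Riemannian $n$-manifold and $N>n$. Every strictly short smooth immersion (embedding) $M\to\R^N$ is a uniform limit of $C^1$ isometric immersions (embeddings).
\end{theorem}

\begin{theorem}[One step of convex integration, {\cite[Chapters 17, 18]{EM}}]\label{thm:CI}
Let $K\subset\R^n$ be a cube, $f:K\to\R^N$ smooth, and $\mathcal R\subset K\times\R^{N\times n}$ open. Let $\mathcal R'_x$ be the set of matrices in $\mathcal R_x$ that agree with $df(x)$ on $\ker dx_1$. Suppose that $\sigma(x)\in\mathcal R_x'$ is continuous, that $\sigma=df$ near $\partial K$, and that $df(x)$ lies in the convex hull of the component of $\mathcal R'_x$ containing $\sigma(x)$. Then $f$ is a uniform limit of smooth maps that equal $f$ near $\partial K$ and have their differential in $\mathcal R$.
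\end{theorem}

\begin{theorem}[Lov\'asz local lemma, {\cite[Chapter 5]{AS}}]\label{thm:LLL}
Consider finitely many events of probability at most $p$, each independent of the family of all the others with at most $d$ exceptions. If $ep(d+1)\leq1$, then with positive probability none of them occurs.
\end{theorem}

\section{Some auxiliary lemmas}\label{sec:aux}

\subsection{Null simplices and boosts}

\begin{lemma}\label{lem:patch}
To each finite ordered list $S$ that forms a short subset of $V$ one can assign, in a Borel measurable way, a finite list $\B(S)$ of null simplices such that
\begin{itemize}
\item[(i)] their union is a graph over $[-2,2]^n$,
\item[(ii)] their union with $S$ is short.
\end{itemize}
If $S$ contains the vertices of a null simplex $\Delta$, then $\Delta\cup\B(S)$ is short.
\end{lemma}

\begin{proof}
Such a list exists by Theorem \ref{thm:brehm}. For fixed lengths of the two lists, the admissible pairs form a semialgebraic set. Take the least possible length of $\B(S)$ and a semialgebraic selection. The last claim holds because $Q(\cdot-q)$ is affine on $\Delta$ for every $q\in V$.
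\end{proof}

For a slope $U$, let $s(U)$ be the smallest singular value of $I+U'$. For a symmetric $n\times n$ matrix $0<D<I$, put $T=(I-D)^{1/2}$ and
\[
\beta_D(x,y',y'')=\big(D^{-1/2}(x+Ty'),\,D^{-1/2}(Tx+y'),\,y''\big).
\]
Then $\beta_D\in G$, and $\beta_D$ maps $\{y=0\}$ onto the graph of $(T,0)$.

\begin{lemma}\label{lem:boost}
Let $N>n$, and let $\Delta$ be a null simplex with slope $U$.
\begin{itemize}
\item[(i)] For almost every $\gamma\in G$ with respect to Haar measure, the slope of $\gamma\Delta$ has $s>0$.
\item[(ii)] If $s(U)\geq\eta$ and $D\leq\delta I$ with $\delta\leq\eta/2\leq1/2$, then the slope $\tilde U$ of $\beta_D\Delta$ satisfies $|\tilde U-(T,0)|\leq C\sqrt\delta/\eta$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The slopes form the Stiefel manifold of $n$-frames in $\R^N$, which is connected since $N>n$. The analytic function $\det(I+U')$ does not vanish identically on it, so its zero set is a null set. The group $G$ acts transitively, hence the map from $\gamma$ to the slope of $\gamma\Delta$ is a submersion.

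(ii) Since $0\leq I-T\leq D$, we have $|(I+TU')^{-1}|\leq2/\eta$. A computation gives
\[
\tilde U'-I=D^{-1/2}(I-T)(U'-I)(I+TU')^{-1}D^{1/2},\qquad
\tilde U''=U''(I+TU')^{-1}D^{1/2}.
\]
Both $|D^{1/2}|$ and $|D^{-1/2}(I-T)|$ are at most $\sqrt\delta$.
\end{proof}

\subsection{Transversal corrugations}

For a map $f$ from an oriented Riemannian three-manifold to $\R^4$ and an $\R^4$-valued field $\zeta$, write $J(df)=\det(df,\zeta)$.

\begin{lemma}\label{lem:corr}
Let $f$ be a smooth short map near a compact set $Y$ that is isometric on an open set $Z$. Let $\zeta$ be continuous with $J(df)>0$. Then there are $c>0$ and smooth maps $f_k$, strictly short near $Y$, such that on $Y$ we have $J(df_k)\geq c$, $f_k\to f$ uniformly, and the defects tend to zero uniformly. Moreover $f_k\to f$ in $C^1$ on compact subsets of $Z$.
\end{lemma}

\begin{proof}
Fix a compact set $Z'\subset Z$. Using a partition of unity, approximate the defect uniformly near $Y$ by a finite sum of terms $a^2dx_1^2$. Here each $a$ is supported in the interior of a coordinate cube that does not meet $Z'$. We add these terms to the induced metric one at a time.

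Let $\xi$ be the vector with $dx_1(\xi)=1$ that is $f^*g_0$-orthogonal to $\ker dx_1$. In the plane $df(\ker dx_1)^\perp$ consider the circle of radius $(|df\,\xi|^2+a^2)^{1/2}$. Replacing $df\,\xi$ by a point of this circle adds exactly $a^2dx_1^2$ to the metric. The function $J$ is linear in this point. The arc on which $J\geq J(df)$ contains the radial projection of $df\,\xi$, and its chord contains $df\,\xi$.

So Theorem \ref{thm:CI} applies, with $\sigma$ given by the radial projection. It adds $a^2dx_1^2$ up to an arbitrarily small error, and it decreases $J$ by an arbitrarily small amount. After the last step we multiply by a constant slightly less than $1$. Now let the errors tend to zero and exhaust $Z$.
\end{proof}

\begin{lemma}\label{lem:deg}
Let $u$ be an orientation preserving smooth embedding of an open three-manifold into $\R^3$ or $S^3$. Let $u_k\to u$ uniformly, where each $u_k$ is continuous, and is smooth with positive Jacobian on each closed simplex of a triangulation. Then $u_k$ is injective on any given compact set for large $k$.
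\end{lemma}

\begin{proof}
Each point is isolated in its fibre and has local degree at least one. For large $k$, the degree of $u_k$ on a fixed neighbourhood of the compact set equals one at every value that $u_k$ takes on that set.
\end{proof}

\section{Proof of the theorem for flat manifolds}\label{sec:flat}

\subsection{Removing a small defect}

\begin{proposition}\label{prop:main}
For $N>n$ there are $\delta_0,C_0>0$, depending only on $n$ and $N$, with the following property. Let $(M,g)$ be a flat $n$-manifold and $Y$ a compact subset of its interior. Let $f\in C^1(M;\R^N)$ have defect $0<D\leq\delta g$ with $\delta\leq\delta_0$. Then there are PL isometries $F_\ell$ of polyhedral neighbourhoods of $Y$ such that, as $\ell\to0$,
\[
\|F_\ell-f\|_{L^\infty(Y)}\to0,\qquad \limsup\|dF_\ell-df\|_{L^\infty(Y)}\leq C_0\sqrt\delta .
\]
\end{proposition}

\begin{proof}
Throughout, $\ell$ is small depending on $f$ and $Y$. Locally we identify $M\times\R^N$ with $V$.

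\medskip
\emph{Step 1: Frames.} Let $d$ be the distance of the continuous Riemannian metric $D$. Choose a maximal $\ell$-separated set $\{p_j\}$ for $d$ in a compact neighbourhood of $Y$. Put $R=20\sqrt n$, and call $j\neq k$ \emph{neighbours} if $d(p_j,p_k)\leq R\ell$. The number of neighbours is bounded in terms of $n$. So we may colour the indices with $m=m(n)$ colours in such a way that neighbours have different colours.

Choose Cartesian coordinates centred at $p_j$ and $f(p_j)$ in which $df(p_j)=(T,0)$. In these coordinates set $b_j=\ell\,\beta_{D(p_j)}$. This affine map sends $\{y=0\}$ to the tangent plane of the graph of $f$.

If $d(p_j,p_k)\leq2mR\ell$, then $b_j^{-1}b_k\in G$. Since $f$ is $C^1$, this element preserves $\{y=0\}$ up to an error $o(1)$, uniformly as $\ell\to0$. Hence it is $o(1)$-close to a map
\begin{equation}\label{eq:trans}
(x,y)\mapsto(Ax+a_{jk},\tilde Ay),\qquad A\in O(n),\ \tilde A\in O(N),\ |a_{jk}|=d(p_j,p_k)/\ell .
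\end{equation}

Fix a compact neighbourhood $\mathcal U$ of the identity in $G$ whose elements move the points of the ball of radius $4\sqrt n$ by at most $1/100$. Choose $h_j\in\mathcal U$ independently, each according to normalized left Haar measure. Put $g_j=b_jh_j$, and call $g_j(0)$ the $j$-th \emph{site}.

\medskip
\emph{Step 2: Patches.} We go through the colours in increasing order and define \emph{patches} $\Sigma_j=g_j\B(S_j)$. The list $S_j$ is the image under $g_j^{-1}$ of the following points: the $j$-th site, the sites of its neighbours, and the vertices of the patches of its neighbours of smaller colour. Since $0\in S_j$, we have $|x|,|y|\leq2\sqrt n$ on $\B(S_j)$.

We claim that at every stage, the sites and patches belonging to two indices with $d(p_j,p_k)\leq2R\ell$ form a short set. This shows in particular that each $S_j$ is short, so the construction can go on.

For two sites the claim follows from \eqref{eq:trans} and the separation of the $p_j$. For neighbours it is preserved by Lemma \ref{lem:patch}. If $d(p_j,p_k)>R\ell$, then in the frame $b_j$ two points belonging to $j$ and $k$ differ by at least $R-4\sqrt n-3$ in $x$, and by at most $4\sqrt n+2$ in $y$. This proves the claim.

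\medskip
\emph{Step 3: The patches form a graph.} The projection of $\Sigma_j$ to $M$ lies within $d$-distance $(4\sqrt n+1)\ell$ of $p_j$. By Step 2, the union of the patches is therefore the graph of a locally $1$-Lipschitz map $F_\ell$, which is a PL isometry.

We show that its domain contains a neighbourhood of $Y$. Let $p_j$ be near $Y$, and work in the frame $b_j$. The patches of $j$ and its neighbours form the graph of a $1$-Lipschitz function $\phi$ with $|\phi|\leq2\sqrt n+1$. By \eqref{eq:trans} and degree theory, the $x$-projection of the $k$-th patch contains the ball of radius $3/2$ about $a_{jk}$. As the set $\{p_k\}$ is maximal, $\phi$ is defined for $|x|\leq R-2$.

The point $b_j(x,\phi(x))$ lies over $\ell D^{-1/2}(x+T\phi'(x))$, where $\phi'$ denotes the first $n$ components of $\phi$. By Brouwer's theorem, $x+T\phi'(x)$ takes every value in the ball of radius $2$. So $F_\ell$ is defined on the $d$-ball of radius $\ell$ about $p_j$, as required. Since $\Sigma_j$ lies within $O(\ell)$ of $(p_j,f(p_j))$, we have $F_\ell\to f$ uniformly.

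\medskip
\emph{Step 4: Choice of the frames.} Let $E_j(\eta)$ be the event that some simplex of $b_j^{-1}\Sigma_j$ has a slope with $s<\eta$. It depends only on the $h_k$ with $k\in I_j$, where $I_j$ is the ball of radius $m$ about $j$ in the neighbour graph. So each event is independent of the family of all but a number $d(n)$ of the others. We claim that
\begin{equation}\label{eq:prob}
\mathbb P(E_j(\eta))\leq p(\eta),\qquad p(\eta)\to0\ \text{ as }\eta\to0,
\end{equation}
with a function $p$ that depends only on $n$ and $N$.

Put $\gamma_k=b_j^{-1}g_k$ for $k\in I_j$. These variables are independent, and their densities are bounded by the reciprocal of the measure of $\mathcal U$. By \eqref{eq:trans} they take values in a compact set $\mathcal K\subset G$ depending only on $n$ and $N$.

The recursion of Step 2 involves only the relative frames. Hence
\[
b_j^{-1}\Sigma_j=\gamma_j\,\Pi\big((\gamma_j^{-1}\gamma_k)_{k\in I_j}\big),
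\]
where $\Pi$ is a Borel function, defined on the Borel set on which the recursion can be carried out. It is determined by the ordered coloured graph $I_j$ with the marked vertex $j$. So only finitely many functions $\Pi$ occur, and they do not depend on $f$ or $\ell$.

For one such $\Pi$, let $\mathcal Z(\eta)\subset\mathcal K^{I_j}$ be the set where the right hand side is defined and contains a simplex with $s<\eta$. Each value of $\Pi$ is a finite list. Thus, as $\eta\to0$, the sets $\mathcal Z(\eta)$ decrease to the set where some simplex has $s=0$.

This limit set is a null set. Indeed, the change of variables to $\gamma_j$ and $(\gamma_j^{-1}\gamma_k)_{k\neq j}$ preserves left Haar measure. For fixed values of the latter, Lemma \ref{lem:boost}(i) applies to $\gamma_j$, and we conclude by Fubini's theorem. So the measure of $\mathcal Z(\eta)$ tends to zero, which proves \eqref{eq:prob}.

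By Theorem \ref{thm:LLL}, there are $\eta=\eta(n,N)\in(0,1)$ and a choice of the $h_j$ for which no $E_j(\eta)$ occurs. Set $\delta_0=\eta/2$. Lemma \ref{lem:boost}(ii) gives $|dF_\ell-df(p_j)|\leq C\sqrt\delta/\eta$ on the projection of $\Sigma_j$. Since $df$ is continuous, the proposition follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
Let $\delta$ be small. In case (i), Theorem \ref{thm:NK} for the metric $(1-\delta)g$ gives a nearby $C^1$ immersion (embedding) $f$ with defect $\delta g$. In case (ii), let $f$ be the given map multiplied by $\sqrt{1-\delta}$. Apply Proposition \ref{prop:main}.

There is $r>0$, independent of $\ell$, such that on every ball of radius $r$ the differential $df$ is within $1/4$ of a fixed linear isometry. If $C_0\sqrt\delta<1/4$ and $\ell$ is small, then $dF_\ell$ is within $1/2$ of that isometry. So $F_\ell$ is injective on the ball. If $f$ is an embedding, points at distance at least $r$ are separated by $F_\ell$ for small $\ell$, by uniform convergence.
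\end{proof}

\section{Proof of the theorem for three-manifolds}\label{sec:three}

Let $L$ be the $1$-skeleton of $P$, so that $P\setminus L$ is flat. Near a vertex, $P$ is a metric cone. Near an interior point of an edge it is the product of a line with a two-dimensional cone $\mathcal C$. There we use coordinates $x=(s,z)$, and $\varphi$ denotes the angle of $z$. We write $|x-A|$ for the distance from $x$ to a nearby point $A\in L$.

We will first construct a short model in which a neighbourhood of $L$ is filled by cones. Then we replace its flat part by a PL isometry and show that the filling survives.

\medskip
\emph{Step 1: Moving $L$ into a hyperplane.} Polar coordinates about the edges and vertices extend the smooth structure of $P\setminus L$ to $P$. Smooth structures on three-manifolds are unique. So in case (ii) there is a smooth embedding $\Phi:P\to\R^4$. In case (i) there is a smooth immersion $\Phi$, since $P$ is parallelizable \cite{Hir}. By general position it is injective on a handlebody neighbourhood $H$ of $L$.

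After composing with a diffeomorphism of $\R^4$, we may assume that $\Phi(H)\subset\R^3\times\{0\}$. To see this, embed $H$ into $\R^3$ and compare the two resulting embeddings of $H\times[-1,1]$ into $\R^4$, with matching orientations. Homotopic arcs in a four-manifold are isotopic, so the $0$-handles and the cores of the $1$-handles can be matched. The framings of a $1$-handle then differ by an element of $\pi_1(SO(3))$. This difference is removed by twisting the handle in $\R^3$, since $\pi_1(SO(2))\to\pi_1(SO(3))$ is onto.

Write $\Phi=(\Phi',\Phi_4)$. Scale $\Phi$ down and insert zigzags, so that $L$ is mapped to a polygonal graph with preservation of length. Its corners are regarded as additional vertices. Reparametrizing near $L$ and rescaling $\Phi_4$, we arrange the following:
\begin{itemize}
\item $\Phi$ is Lipschitz and is a smooth immersion off $L$, and $\Phi_4$ is $1/4$-Lipschitz.
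\item Near each vertex, $\Phi$ is homogeneous and preserves the distance to that vertex.
\item Near each edge, $\Phi'(s,z)=(s,\Phi_s(z))$ in suitable Cartesian coordinates, where $\Phi_s$ is homogeneous and $|\Phi_s(z)|=|z|$.
\end{itemize}
In case (ii), after shrinking $H$, there is $h>0$ such that $\Phi'(H)\times[-h,h]$ meets $\Phi(P)$ only in $\Phi(H)$. In case (i) put $h=1$. In that case all statements on injectivity below refer to the part that belongs to $H$; elsewhere only local injectivity is claimed.

\medskip
\emph{Step 2: Apexes and fillings.} Place a ball of small radius $r<h/2$ about each vertex. Cover the rest of each edge by a chain of an odd number of much smaller balls, centred on the edge, such that consecutive balls touch in one point. We call the centres $A$ \emph{apexes} and denote the radii by $r_A$. Two apexes are \emph{adjacent} if their balls touch. Put $\sigma_A=-1$ at the vertices, and let the signs alternate along the chains.

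Choose slightly larger balls $U_A\subset H$, disjoint for non-adjacent apexes, on which $\Phi$ preserves the distance to $A$. We may assume that $\Phi_s$ does not depend on $s$ near the points of contact. For small $\e$ set
\[
f_0=(\e\Phi',\Phi_4),\qquad q_A=\big(\e\Phi'(A),\,\sigma_A\sqrt{1-\e^2}\,r_A\big).
\]
Then $f_0$ is $1/2$-Lipschitz, and $|q_A-q_B|=|A-B|$ for adjacent $A,B$.

For a map $F$ into $\R^4$ we define
\[
\psi_A(x)=|F(x)-q_A|^2-|x-A|^2\qquad(x\in U_A).
\]
Let $X$ be the part of the domain of $F$ where no $\psi_A$ is positive. Its \emph{faces} are the sets $A^*=X\cap\{\psi_A=0\}$, and its \emph{corners} are the sets $c_{AB}=A^*\cap B^*$.

Let $\hat X$ be obtained from $X$ by attaching the \emph{cones} $A*A^*$ and the \emph{spindles} $[A,B]*c_{AB}$, where $*$ denotes the abstract join. Affine interpolation defines two maps,
\[
\iota:\hat X\to P,\qquad \hat F:\hat X\to\R^4 .
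\]
The first extends the inclusion. The second extends $F$ and sends $A$ to $q_A$. For $F=f_0$ we have $\psi_A=(1-\e^2)(r_A^2-|x-A|^2)$, so the corners are the points of contact. These lie on $L$, and we now open them up into circles.

\medskip
\emph{Step 3: The model.} Fix adjacent $A,B$ with $\sigma_A=-1$, and write $a=r_A$, $b=r_B$. Centre the coordinates $(s,z)$ at the point of cont, so that $A=(-a,0)$ and $B=(b,0)$. In $\R^4$ use Cartesian coordinates $(y_1,y^\perp,v)\in\R\times\R^2\times\R$ in which $q_A=(0,0,-a)$, $q_B=(0,0,b)$, and
\[
f_0(s,z)=\e\big(\sqrt{1-\e^2}\,s,\ \Phi_s(z),\ \e s\big).
\]
For any map $F=(y,v)$, putting $w=|F|^2-|x|^2$, we have
\begin{equation}\label{eq:psi}
\psi_A=w+2a(v-s),\qquad\psi_B=w-2b(v-s).
\end{equation}

Choose a smooth closed curve in the open upper hemisphere that is a graph in polar coordinates, and whose length is the cone angle of $\mathcal C$. The cone over this curve gives an isometric embedding $z\mapsto(\Gamma(z),t(z))\in\R^2\times\R$ of $\mathcal C$. Here $t$ is comparable to $|z|$, and $\Gamma$ is a bi-Lipschitz map onto $\R^2$, which we orient like $\Phi_s$. The ridge
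\[
\Xi(s,z)=(s,\Gamma(z),t(z))
\]
is an isometric parametrization of a Lipschitz graph over $y$-space.

There is a Lipschitz parametrization $\Psi$ of such a graph that equals $\Xi$ near $0$, equals $f_0/\e$ for $|x|\geq1$, and is a smooth immersion off the axis. To obtain it, interpolate first between the $y$-components and then between the graph functions. Its Lipschitz bounds can be taken independent of $\e$. We now fix $\e$ such that $\e\operatorname{Lip}\Psi\leq1/2$.

With $\eta\ll\rho_0\ll\rho_1\ll\rho\ll1$, we modify $f_0$ on $\{|x|\leq\rho\}$ in three steps.
\begin{itemize}
\item Replace $f_0$ by $\e\rho\Psi(x/\rho)$. This map equals $\e\Xi$ for $|x|\leq\rho_1$.
\item For $|x|\leq\rho_1$, replace $\e\Xi$ by $\mu(|x|)\Xi$. Here $\mu$ is smooth and nonincreasing, $\mu=1$ on $[0,\rho_0]$, $\mu=\e$ near $\rho_1$, and $(\tau\mu(\tau))'>0$.
\item Subtract $\eta\chi$ from $y_1$. Here $\chi$ is a cut-off function supported in $\{|x|<\rho\}$ that equals $1$ for $|x|\leq\rho_1$.
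\end{itemize}
Doing this at all points of contact gives a short map $f$, which is a smooth immersion off $L$. It is isometric on $Z=\{|x|<\rho_0\}\setminus L$.

Near each point of contact, the image of $f$ is a graph over $y$-space with Lipschitz constant independent of $\rho$. The rays from $q_A$ or $q_B$ that meet the modified part make an angle $O(\rho)$ with the $v$-axis. Hence, for small $\rho$ and every apex $A$:
\begin{equation}\label{eq:rays}
\text{each ray from $q_A$ through $f(U_A)$ meets $f(H)$ only once, transversally off $f(L)$.}
\end{equation}
Since $f$ is short, it follows that $|f-q_A|-|x-A|$ decreases strictly along the rays from $A$ that are not contained in $L$. So the sets $\{\psi_A>0\}$ are star-shaped. They cover $L$. Indeed, at $(s,0)$ with $0<|s|\leq\rho$ we have $|v|\leq2|s|/3$ and $w\geq-s^2$, so one of the two functions in \eqref{eq:psi} is positive. At $x=0$ both equal $\eta^2$.

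\medskip
\emph{Step 4: The filling of the model is embedded.} By \eqref{eq:psi}, the corner is the set where $w=0$ and $v=s$. For $|x|\geq\rho_1$ we have $w<0$. If $\rho_0\leq|x|\leq\rho_1$ and $v=s$, then $s=\mu t\geq c\e\rho_0$, and so $w\leq\eta^2-2\eta\mu s<0$.

It remains to look at $Z$. There $w=\eta^2-2\eta s$, and $X$ is the wedge
\begin{equation}\label{eq:wedge}
\Big(1-\frac\eta b\Big)\Big(s-\frac\eta2\Big)\leq t-\frac\eta2\leq\Big(1+\frac\eta a\Big)\Big(s-\frac\eta2\Big).
\end{equation}
Thus $c_{AB}$ is the single circle $\{s=t=\eta/2\}$, and $(\psi_A,\psi_B,\varphi)$ are coordinates near it. In each half-plane $\{\varphi=\text{const}\}$, the star-shaped curves $\{\psi_A=0\}$ and $\{\psi_B=0\}$ cross exactly once. So the cones and spindles tile the complement of $X$, and $\iota$ is a homeomorphism.

Next we show that $\hat f$ is injective. Define $\varrho(y^\perp)$ by $\varrho(\Gamma(z))=t(z)$, and use the coordinates $(y_1,\varrho,v)$ for fixed $\varphi$. The image of the wedge \eqref{eq:wedge} lies in the plane $\{v=\varrho\}$. Apart from their bases, the cones over its two faces lie in $\{v<\varrho\}$ and $\{v>\varrho\}$ respectively. The spindle is a triangle in the plane $\{y_1+\varrho=0\}$. The wedge and the two cones lie in $\{y_1+\varrho\geq0\}$, and meet this plane only along the two sides of the triangle that they share with it.

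So these four planar pieces form an embedded surface, and distance to the axis is comparable in the domain and in the image. Let $W\subset\hat X$ consist of a small neighbourhood of $c_{AB}$ in $X$, the cones over the parts of the faces in it, and the spindle. We have shown that $\iota$ and $\hat f$ are bi-Lipschitz embeddings on $W$.

For the remaining pieces we argue as follows.
\begin{itemize}
\item By \eqref{eq:rays}, each cone is embedded and meets $f(H)$ only in its base. It lies below $f(H)$ if $\sigma_A=-1$, and above if $\sigma_A=1$. By the choice of $h$ it avoids $f(P\setminus H)$.
\item As $\rho\to0$, the cones tend to straight cones over round spheres, and the spindles tend to the segments $[q_A,q_B]$. For apexes of equal sign the corresponding closed balls are disjoint. So for small $\rho$, cones of equal sign are disjoint, a spindle avoids all cones except its own two, and two spindles meet at most in a common apex.
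\item Seen from $q_A$ or $q_B$, the spindle subtends an angle $O(\eta)$. By \eqref{eq:rays}, it can meet $f(X)$ or its own two cones only in points generated by $Z$. These were treated above.
\end{itemize}
Hence $\hat f$ is injective. The set $X$ of the model is a compact subset of $P\setminus L$, and from now on we call it $X_f$.

\medskip
\emph{Step 5: Passing to a PL isometry.} Remove from the faces of $X_f$ very small neighbourhoods of the corners, well inside $W$. The remaining parts are disjoint compact sets. Choose disjoint two-sided collars of them, foliated by rays from the respective apex.

Using \eqref{eq:rays} and a partition of unity, choose a continuous field $\zeta$ near $X_f$ with $J(df)>0$, such that $\zeta=\pm(f-q_A)$ on the collar of $A^*$. Apply Lemma \ref{lem:corr} and then Proposition \ref{prop:main}. We obtain PL isometries $F_k$ of a compact polyhedral neighbourhood $Y\subset P\setminus L$ of $X_f$ such that
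\begin{equation}\label{eq:Fk}
F_k\to f\ \text{uniformly},\qquad F_k\to f\ \text{in }W^{1,\infty}\text{ near the corners},\qquad J(dF_k)\geq c>0 .
\end{equation}

Let $X_k$, $\hat X_k$, $\iota_k$ and $\hat F_k$ be the objects that Step 2 associates with $F_k$. By uniform convergence, $X_k$ and its faces and corners lie in arbitrarily small neighbourhoods of those of the model. For large $k$ we have the following three local descriptions, each on pieces of a size independent of $k$.

\smallskip
(a) \emph{In the flat part.} On a small ball, project along the value of $\zeta$ at the centre. By \eqref{eq:Fk} and Lemma \ref{lem:deg}, $F_k$ is injective on this ball.

\smallskip
(b) \emph{Along a collar.} By \eqref{eq:Fk}, no simplex of $F_k$ is tangent there to a ray from $q_A$. Therefore $|F_k-q_A|-|x-A|$ decreases strictly along rays from $A$, and it changes sign across the collar. So the face is a radial graph, and it converges to the face of the model. By \eqref{eq:rays} and Lemma \ref{lem:deg}, the map $(F_k-q_A)/|F_k-q_A|$ is injective on a slightly smaller collar. Hence $\iota_k$ and $\hat F_k$ are injective on the part of $X_k$ in that collar together with the cone over its face.

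\smallskip
(c) \emph{Along a corner.} The functions $(\psi_A,\psi_B,\varphi)$ formed with $F_k$ converge in $W^{1,\infty}$ to those of the model. So they are bi-Lipschitz coordinates too. They identify $X_k$ with $X_f$ near the corner, by maps that converge to the identity in $W^{1,\infty}$. Extend this identification to $W$ by joins. Then $\iota_k$ and $\hat F_k$ converge on $W$, in Lipschitz norm, to the bi-Lipschitz embeddings $\iota$ and $\hat f$. Hence they are injective there.

\smallskip
Suppose that for infinitely many $k$, two distinct points have the same image under $\hat F_k$, or under $\iota_k$. Pass to a subsequence along which both points converge. Their limits coincide, by Step 4. If the common limit is not an apex, then both points eventually lie in one of the pieces (a), (b), (c). This is a contradiction.

Near an apex, both maps are homogeneous. So in that case we first move the two points outwards along their rays, to a fixed distance from the apex, and then argue in the same way.

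Thus $\iota_k$ and $\hat F_k$ are injective for large $k$. By (b) and (c), the compact space $\hat X_k$ is a three-manifold without boundary away from the apexes. By invariance of domain and the connectedness of $P$, the map $\iota_k$ is a homeomorphism.

Finally, $\psi_A$ is affine on each simplex on which $F_k$ is isometric. So $X_k$, its faces and its corners are polyhedra, and we triangulate them compatibly. The cones and spindles then consist of Euclidean tetrahedra. Each is spanned by an apex and a triangle of its face, or by two adjacent apexes and an edge of their corner.

All six edge lengths of such a tetrahedron are preserved. This holds because $F_k$ is isometric, because $\psi_A=0$ on $A^*$, and because $|q_A-q_B|=|A-B|$. Therefore $\hat F_k\circ\iota_k^{-1}:P\to\R^4$ is a PL isometry. It is an immersion in case (i) and an embedding in case (ii). This proves Theorem \ref{thm:three}. \qed

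\end{document}
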